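\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\ddbar}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\KR}{\mathcal{KR}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\begin{center}
{\large\bf Ricci curvature of degenerating K\"ahler-Ricci solitons on Fano manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Ricci curvature of a K\"ahler-Ricci soliton on an $n$-dimensional Fano manifold is bounded in $L^p$ for every finite $p$, by a constant depending only on $n$ and $p$. Pointwise it is at most $C\exp(C\sqrt{\log(1/r)})$, where $r$ is the curvature radius, and the scalar curvature is uniformly Lipschitz. This strengthens the compactness theorems of Phong-Song-Sturm and Guo-Phong-Song-Sturm. The same estimates hold along the K\"ahler-Ricci flow on any Fano manifold, extending the $L^4$ estimate of Tian-Zhang to all finite exponents.
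\end{abstract}

\section{Introduction}

A K\"ahler-Ricci soliton on a Fano manifold $X$ of complex dimension $n\geq 2$ is a K\"ahler metric $g$ whose Ricci potential $u$ satisfies
\begin{equation}\label{soliton}
R_{i\bar j}+u_{i\bar j}=g_{i\bar j},\qquad u_{ij}=0.
\end{equation}
In Riemannian notation, which we use for the Laplacian, the gradient and the scalar curvature $R$, this reads $\Ric+\nabla^2u=g$.

Building on \cite{DS, TZ1, Z}, Phong, Song and Sturm \cite{PSS} proved a partial $C^0$ estimate for solitons with bounded Futaki invariant. They deduced that such solitons subconverge to solitons on $\mathbb{Q}$-Fano varieties with log terminal singularities, and they asked two questions. The first, whether the Futaki invariant is bounded in terms of $n$, was answered affirmatively by Guo, Phong, Song and Sturm \cite{GPSS} using the work of Birkar \cite{Bi}. The second asks whether the Ricci curvature of the limits is bounded on the regular part. It is the subject of this paper.

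\begin{definition}
We write $\KR(n)$ for the set of all K\"ahler-Ricci solitons $(X,g)$ on Fano manifolds of dimension $n$. The curvature radius $r(x)$ at a point $x$ of a possibly incomplete Riemannian manifold is the supremum of those $s\in(0,1]$ for which $B(x,s)$ is relatively compact and $|\Rm|\leq s^{-2}$ on $B(x,s)$.
\end{definition}

Our main result is the following a priori estimate.

\begin{theorem}\label{main}
There exist $C=C(n)$ and $\delta=\delta(n)>0$ such that every $(X,g)\in\KR(n)$ satisfies
\begin{eqnarray}
|\Ric|(x)&\leq& C\exp\Big(C\sqrt{\log(1/r(x))}\Big)\quad\text{for all }x\in X,\label{pt}\\
\int_X\exp\Big(\delta\log^2(2+|\Ric|)\Big)\,dV_g&\leq& C,\label{int}\\
\sup_X|\nabla R|&\leq& C.\label{grad}
\end{eqnarray}
In particular, $\|\Ric\|_{L^p(X,g)}\leq C^p$ for every $1\leq p<\infty$.
\end{theorem}

Since $\nabla R=2\Ric(\nabla u)$ on a soliton, (\ref{grad}) is a uniform $L^\infty$ bound for the Ricci tensor applied to the soliton vector field. Theorem \ref{main} gives a stronger form of the compactness theorem.

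\begin{theorem}\label{comp}
Let $(X_i,g_i)$ be a sequence in $\KR(n)$. As in \cite{PSS,GPSS}, pass to a subsequence converging in the Gromov-Hausdorff topology to a $\mathbb{Q}$-Fano variety $X_\infty$, and smoothly to a soliton $g_\infty$ on $X_\infty^{reg}$. Then:
\begin{enumerate}
\item The estimates (\ref{pt})--(\ref{grad}) hold on $(X^{reg}_\infty,g_\infty)$. In particular $\Ric(g_\infty)\in L^p$ for all $p<\infty$.
\item $R(g_\infty)$ extends to a $C(n)$-Lipschitz function on $X_\infty$, and $R(g_i)$ converges to it uniformly.
\item $\Ric(g_i)$ converges to $\Ric(g_\infty)$ strongly in every $L^p$. That is, there are compact domains $K_i$ exhausting $X^{reg}_\infty$ and embeddings $\Phi_i:K_i\to X_i$ realizing the smooth convergence such that, for all $1\leq p<\infty$,
$$\int_{K_i}|\Phi_i^*\Ric(g_i)-\Ric(g_\infty)|^p\,dV_{g_\infty}+\int_{X_i\setminus\Phi_i(K_i)}|\Ric(g_i)|^p\,dV_{g_i}\longrightarrow 0.$$
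\end{enumerate}
\end{theorem}

The proof does not use self-similarity, so it also applies to the flow.

\begin{theorem}\label{flow}
Let $g(s)$, $s\geq0$, solve $\partial_sg=g-\Ric(g)$ on a Fano manifold $X$, with initial K\"ahler form in $2\pi c_1(X)$. Then all the estimates of Theorem \ref{main} hold for $g(s)$, with constants depending only on $(X,g(0))$.
\end{theorem}

The strongest earlier estimates known to us are the following. Perelman bounded $R$ and $|\nabla u|$ along the flow (see \cite{ST}). Tian and Zhang \cite{TZ2} bounded $\Ric$ in $L^4$. Pointwise, a scalar curvature bound gives $|\Ric|\leq Cr^{-1}$ \cite{W,BZ}. The regularity theory of \cite{TZ2} assumes an $L^p$ bound on $\Ric$ with $p>n$, which was thus available for $n\leq3$. Theorem \ref{flow} verifies this assumption in every dimension. It does not give a new proof of the Hamilton-Tian conjecture \cite{CW,Ba1}, because we use an estimate from \cite{Ba1}. For recent work on the scalar curvature at general finite time singularities, and on the complex structure of singular shrinkers, see \cite{JS} and \cite{HZ}.

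The Ricci form equals $\omega-d\eta$, where $\eta=d^cu$ is a bounded $1$-form which, after rescaling, solves the Hodge heat equation along the flow. One cannot expect to control the full derivative $\nabla\eta$ of such a form. For example, the Ricci-flat cone over the three-dimensional node carries harmonic functions of degree $3/2$. The exterior derivative behaves much better. We estimate it by duality, using an almost monotonicity formula for divergence-free vector fields (Proposition \ref{mono}) whose error term is governed by Perelman's entropy.

The mechanism is a parabolic, quantitative form of a known spectral gap for $1$-forms on Ricci-flat cones \cite{CT}. That gap underlies the Liouville theorems for subquadratic harmonic functions of Conlon-Hein \cite{CH}, Hein-Sun \cite{HS} and Chiu \cite{Ch}. Chiu's paper, which treats singular cones through harmonic $1$-forms, is the closest in spirit to ours. We also use the weighted form of Yano's identity \cite{Y} (compare \cite{CM}) and the logarithmic Sobolev inequality of Hein-Naber \cite{HN}.

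We close the introduction with what remains open.

\medskip
\noindent$\bullet$ Is $|\Ric|\leq C(n)$ on $\KR(n)$? We do not prove this, so the second question of \cite{PSS} is not completely answered here. Estimate (\ref{pt}) misses it by a factor which grows more slowly than every power of $1/r$.

\medskip
\noindent$\bullet$ Let $e_x(\tau)$ be the $L^2$ norm of the tensor in Perelman's monotonicity formula for the conjugate heat kernel based at $x$; see (\ref{defE}). Our proof gives
\begin{equation}\label{dini}
|\Ric|(x)\leq C(n)\exp\Big(3\int_0^1e_x(\tau)\,d\tau\Big).
\end{equation}
Entropy monotonicity bounds $\int_0^1\tau e_x^2\,d\tau$. Is $\int_0^1e_x\,d\tau$ also uniformly bounded? By (\ref{dini}), this would settle the previous question.

\section{Geometric estimates}

We treat solitons and flows together. Let $\mu[g,\tau]$ be Perelman's functional \cite{P}. It satisfies $\mu[cg,c\tau]=\mu[g,\tau]$, and $\mu[g_t,\tau-t]$ is nondecreasing along a Ricci flow $\partial_tg_t=-2\Ric(g_t)$.

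\begin{definition}
Let $g_t$, $t\in[-2,1/2)$, be a K\"ahler solution of $\partial_tg_t=-2\Ric(g_t)$ on a Fano manifold $X$ of dimension $n$, with $[\omega_t]=(1-2t)2\pi c_1(X)$. Define $u_t$, up to a constant, by
\begin{equation}\label{pot}
\Ric(\omega_t)+\ddbar u_t=\frac{\omega_t}{1-2t}.
\end{equation}
For $A\geq1$, we call the flow $A$-admissible if
$$|R|+|\nabla u_t|^2\leq A\ \text{ on }X\times[-2,0],\qquad \inf_{0<\tau\leq5}\mu[g_{-2},\tau]\geq-A.$$
\end{definition}

\begin{lemma}\label{adm}
Every $(X,g)\in\KR(n)$ is the time zero slice of an $A$-admissible flow with $A=A(n)$. If $g(s)$ is as in Theorem \ref{flow}, the same holds for every $g(s_0)$ with $s_0\geq\log5$, with $A$ depending only on $(X,g(0))$.
\end{lemma}

\begin{proof}
Let $(X,g)\in\KR(n)$ and normalize $u$ by $\int_Xe^{-u}dV_g=\Vol(X,g)$. The Futaki invariant is bounded in terms of $n$ by \cite{GPSS}, so \cite[Proposition 2.1]{PSS} gives
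\begin{equation}\label{perel}
|u|+|\nabla u|^2+|R|+\mathrm{diam}(X,g)\leq C(n).
\end{equation}
Also $1\leq c_1(X)^n\leq C(n)$ by \cite{KMM}. On a shrinking soliton, $\mu[g,1/2]$ is attained by the suitably normalized soliton potential \cite{CN}. Hence $\mu[g,1/2]\geq-C(n)$.

Put $g_t=(1-2t)\Psi_t^*g$, where $\Psi_t$ is generated by $\nabla u/(1-2t)$ and $\Psi_0=\mathrm{id}$. This is a K\"ahler-Ricci flow with $u_t=u\circ\Psi_t$, so (\ref{perel}) bounds $R$ and $|\nabla u_t|$ for $t\leq0$. For $\tau>0$ and $t<0$,
$$\mu[g,\tau]\geq\mu[g_t,\tau-t]=\mu\Big[g,\frac{\tau-t}{1-2t}\Big].$$
Since $\mu[g,\cdot]$ is continuous, letting $t\to-\infty$ gives $\mu[g,\tau]\geq\mu[g,1/2]$ for all $\tau$. By scale invariance the same lower bound holds for $g_{-2}$.

For the second statement put $g_t=(1-2t)\,g(s_0-\log(1-2t))$. Perelman's estimates \cite{ST} bound $R$ and $|\nabla u_t|$. This flow is a parabolic rescaling of the unnormalized flow starting from $g(0)$. Monotonicity therefore gives, for $0<\tau\leq5$,
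$$\mu[g_{-2},\tau]\geq\inf_{0<\tau'\leq2}\mu[g(0),\tau']>-\infty.\qedhere$$
\end{proof}

We next collect the known facts about admissible flows that we need. Write $r(x,t)$ for the curvature radius of $g_t$, and $K(x,t;y,s)$, $s<t$, for the heat kernel along the flow.

\begin{lemma}\label{known}
There exist $\epsilon\in(0,1)$ and $C$, depending only on $n$ and $A$, such that for every $A$-admissible flow and every $(x,t)\in X\times[-1,0]$:
\begin{enumerate}
\item with $r_0=\epsilon\, r(x,t)$, we have $|\Rm|\leq r_0^{-2}$ on $B_{g_t}(x,r_0)\times[t-r_0^2,t]$;
\item $\int_Xr(\cdot,t)^{-3}\,dV_{g_t}\leq C$;
\item $K(x,0;\cdot,-\tau)\leq C\tau^{-n}$ for $0<\tau\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 is the backward pseudolocality theorem \cite[Theorem 1.5]{BZ}, applied at the scale $\min\{r(x,t),A^{-1/2}\}$.

By \cite[Theorem 1.7]{Ba1}, the bounds on $R$ and $\mu$ imply that the integral of $r(\cdot,t)^{-3}$ over any ball of radius $1/2$ is at most $C(n,A)$. The volume of $(X,g_t)$ is at most $C(n)$ by \cite{KMM}, and balls of radius $1/4$ have volume at least $\kappa(n,A)>0$ by \cite{P}. So $X$ is covered by a bounded number of balls of radius $1/2$, which gives item 2.

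Item 3 is the heat kernel bound \cite[Theorem 7.1]{Ba2}. Its constant depends only on lower bounds for $R$ and for the pointed Nash entropy, and the latter is at least $-A$.
\end{proof}

The K\"ahler condition enters the proof through the next lemma. We use $d^c=\frac{\sqrt{-1}}2(\overline\partial-\partial)$, so that $dd^c=\ddbar$.

\begin{lemma}\label{eta}
Along an $A$-admissible flow, the real $1$-form $\eta=(1-2t)\,d^cu_t$ satisfies
\begin{equation}\label{heat}
\partial_t\eta=\Delta\eta-\Ric(\eta),
\end{equation}
where $\Delta$ is the rough Laplacian. Moreover, on $X\times[-2,0]$,
$$|\eta|\leq3\sqrt A,\qquad(1-2t)\Ric(\omega_t)=\omega_t-d\eta.$$
\end{lemma}

\begin{proof}
Write $\lambda=1-2t$. We have $\partial_t\Ric(\omega_t)=\ddbar R$. From (\ref{pot}) we also have $\partial_t(\omega_t/\lambda)=(2/\lambda)\ddbar u_t$ and $R=2n/\lambda-\Delta u_t$. Differentiating (\ref{pot}) gives
$$\partial_tu_t=\Delta u_t+\frac2\lambda u_t+c(t).$$
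Hence $\lambda u_t$ solves the heat equation up to a function of $t$. The right side of (\ref{heat}) is the Hodge Laplacian, which commutes with $d^c$ on a K\"ahler manifold, and $d^c$ does not depend on $t$. This proves (\ref{heat}). The remaining assertions follow from $|d^cu|=\frac12|\nabla u|$ and (\ref{pot}).
\end{proof}

\section{Weighted $L^2$-estimates}

In this section and the next, $g_t$, $t\in[-1,0]$, is an arbitrary Ricci flow on a closed connected manifold $M$ of real dimension $m$. Fix $x\in M$, put $\tau=-t$, and define probability measures
$$d\nu_\tau=K(x,0;\cdot,-\tau)\,dV_{g_{-\tau}}=(4\pi\tau)^{-m/2}e^{-f}dV_{g_{-\tau}}.$$
All tensors and norms under $\int\cdots d\nu_\tau$ are taken at time $-\tau$. We set
\begin{equation}\label{defE}
E=\Ric+\nabla^2f-\frac{g}{2\tau},\qquad e(\tau)=e_x(\tau)=\Big(\int_M|E|^2d\nu_\tau\Big)^{1/2}.
\end{equation}
By \cite{P}, the entropy $\cW(\tau)=\int_M\big(\tau(R+|\nabla f|^2)+f-m\big)d\nu_\tau$ is nonpositive and satisfies $\cW'=-2\tau e^2$. The Cauchy-Schwarz inequality then gives, for $0<r_0\leq1$,
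\begin{equation}\label{CS}
\int_{r_0^2}^1e\,d\tau\leq\Big(\int_{r_0^2}^12\tau e^2d\tau\Big)^{1/2}\Big(\int_{r_0^2}^1\frac{d\tau}{2\tau}\Big)^{1/2}\leq\sqrt{|\cW(1)|\log(1/r_0)}.
\end{equation}
We also need the logarithmic Sobolev inequality of \cite{HN}, valid on every such flow: for smooth $\phi>0$ with $N=\int_M\phi\,d\nu_\tau$,
\begin{equation}\label{LSI}
\int_M\phi\log\frac\phi N\,d\nu_\tau\leq\tau\int_M\frac{|\nabla\phi|^2}{\phi}\,d\nu_\tau.
\end{equation}

Let
$$\Box=\partial_t-\Delta,\qquad\cD=\partial_\tau-\Delta+2\nabla_{\nabla f},\qquad\dv_fZ=\dv Z-\langle\nabla f,Z\rangle.$$
The $\nu_\tau$-integral of a weighted divergence vanishes, so $\int\Delta\phi\,d\nu_\tau=\int\langle\nabla f,\nabla\phi\rangle d\nu_\tau$. Together with the conjugate heat equation, this shows that for any smooth function $\phi$
\begin{equation}\label{diff}
\frac d{d\tau}\int_M\phi\,d\nu_\tau=-\int_M\Box\phi\,d\nu_\tau=\int_M\cD\phi\,d\nu_\tau.
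\end{equation}

Fix $0<\tau_0\leq1$. For vector fields $Z$ on $M\times[\tau_0,1]$ we consider the equation
\begin{equation}\label{adj}
\partial_\tau Z=\Delta Z-2\nabla_{\nabla f}Z-\Ric(Z).
\end{equation}
It is a linear parabolic system in $\tau$ with smooth coefficients, so it can be solved with any smooth data at $\tau_0$. Since $\partial_\tau g=2\Ric$, the Ricci terms cancel in the evolution of the norms, and solutions of (\ref{heat}) and (\ref{adj}) satisfy
\begin{equation}\label{norms}
\Box|\eta|^2=-2|\nabla\eta|^2,\qquad\cD|Z|^2=-2|\nabla Z|^2.
\end{equation}

\begin{lemma}\label{dual}
If $\eta$ solves (\ref{heat}) and $Z$ solves (\ref{adj}), then $\int_M\eta(Z)\,d\nu_\tau$ is independent of $\tau$. If $\dv_fZ=0$ at $\tau_0$, then $\dv_fZ=0$ for all $\tau\in[\tau_0,1]$.
\end{lemma}

\begin{proof}
In an orthonormal frame,
$$(\partial_\tau+\Delta)\big(\eta(Z)\big)=2\,\eta(\Delta Z-\nabla_{\nabla f}Z)+2\,(\nabla_i\eta)(\nabla_iZ).$$
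The right side is twice the weighted divergence of the vector field with components $\eta(\nabla_iZ)$. The first claim follows from (\ref{diff}).

For the second, let $\tau_1\in(\tau_0,1]$ and solve $\Box F=0$ on $[-\tau_1,0]$ with arbitrary smooth initial data. Then $dF$ solves (\ref{heat}), so
$$\int_MdF(Z)\,d\nu_{\tau_1}=\int_MdF(Z)\,d\nu_{\tau_0}=0.$$
Since $F(\cdot,-\tau_1)$ is arbitrary, $\dv_fZ=0$ at $\tau_1$.
\end{proof}

The following almost monotonicity formula is the key step.

\begin{proposition}\label{mono}
If $Z$ solves (\ref{adj}) and $\dv_fZ=0$, then
\begin{equation}\label{monoeq}
\frac d{d\tau}\Big(\tau\int_M|Z|^2d\nu_\tau\Big)=-\tau\int_M|L_Zg|^2d\nu_\tau-2\tau\int_ME(Z,Z)\,d\nu_\tau.
\end{equation}
\end{proposition}

\begin{proof}
Commuting derivatives gives, for any vector field,
$$\dv_f(\nabla_ZZ)=\nabla_iZ_j\nabla_jZ_i+Z(\dv_fZ)+(\Ric+\nabla^2f)(Z,Z).$$
We integrate this, using $\dv_fZ=0$ and $|L_Zg|^2=2|\nabla Z|^2+2\nabla_iZ_j\nabla_jZ_i$. The result is
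$$\int_M|\nabla Z|^2d\nu_\tau=\frac12\int_M|L_Zg|^2d\nu_\tau+\frac1{2\tau}\int_M|Z|^2d\nu_\tau+\int_ME(Z,Z)\,d\nu_\tau.$$
On the other hand, (\ref{diff}) and (\ref{norms}) give $\frac d{d\tau}\int|Z|^2d\nu_\tau=-2\int|\nabla Z|^2d\nu_\tau$. The two identities imply (\ref{monoeq}).
\end{proof}

Since $E$ is controlled only in $L^2$, we need an $L^4$ bound for $Z$. It comes from the argument of Gross \cite{G}; the version for the forward heat equation is in \cite{Ba2}.

\begin{lemma}\label{hyper}
If $Z$ solves (\ref{adj}) and $\tau_0\leq\sigma\leq1/3$, then $\|Z\|_{L^4(\nu_{3\sigma})}\leq\|Z\|_{L^2(\nu_\sigma)}$.
\end{lemma}

\begin{proof}
For $\gamma>0$ let $w=(|Z|^2+\gamma)^{1/2}$. By (\ref{norms}), $2w\cD w=2|\nabla w|^2-2|\nabla Z|^2\leq0$. Put
$$p(\tau)=1+\frac\tau\sigma,\qquad N=\int_Mw^pd\nu_\tau,\qquad I=\int_Mw^{p-2}|\nabla w|^2d\nu_\tau.$$
By (\ref{diff}), $N'\leq p'\int w^p\log w\,d\nu_\tau-p(p-1)I$. Applying (\ref{LSI}) to $w^p$, we find
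$$\frac d{d\tau}\frac{\log N}p\leq\frac1{p^2N}\Big(p'\int_Mw^p\log\frac{w^p}N\,d\nu_\tau-p^2(p-1)I\Big)\leq\frac IN\big(\tau p'-(p-1)\big)=0.$$
Since $p(\sigma)=2$ and $p(3\sigma)=4$, the lemma follows on letting $\gamma\to0$.
\end{proof}

We can now show that, modulo exact forms, solutions of (\ref{heat}) vanish almost to first order at $(x,0)$.

\begin{proposition}\label{decay}
Let $\eta$ solve (\ref{heat}) on $M\times[-1,0]$ and let $0<\tau_0\leq1$. There is a smooth function $F$ on $M$ such that
\begin{equation}\label{decayeq}
\int_M|\eta-dF|^2d\nu_{\tau_0}\leq3\tau_0\exp\Big(6\int_{\tau_0}^1e\,d\tau\Big)\int_M|\eta|^2d\nu_1.
\end{equation}
\end{proposition}

\begin{proof}
At time $-\tau_0$ the function $\dv_f\eta$ has $\nu_{\tau_0}$-mean zero, so we can solve $\dv_f\nabla F=\dv_f\eta$. Let $Z$ be the solution of (\ref{adj}) which at $\tau_0$ is the vector field dual to $\eta-dF$. By Lemma \ref{dual}, $\dv_fZ=0$ for all $\tau$. Put
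$$a(\tau)=\tau\int_M|Z|^2d\nu_\tau,\qquad S=\int_M|\eta-dF|^2d\nu_{\tau_0},$$
so that $a(\tau_0)=\tau_0S$.

The integral $\int|Z|^2d\nu_\tau$ is nonincreasing, so $a(\tau)\leq3\tau_0S$ for $\tau\leq3\tau_0$. For $\tau\geq3\tau_0$, Proposition \ref{mono} and Lemma \ref{hyper} give
$$a'(\tau)\leq2\tau e(\tau)\|Z\|^2_{L^4(\nu_\tau)}\leq2\tau e(\tau)\|Z\|^2_{L^2(\nu_{\tau/3})}=6e(\tau)\,a(\tau/3).$$
Hence $b(\tau)=\max_{[\tau_0,\tau]}a$ satisfies $b(\tau)\leq3\tau_0S+6\int_{\tau_0}^\tau e\,b$ for all $\tau\in[\tau_0,1]$. By Gronwall's inequality,
$$a(1)\leq3\tau_0S\exp\Big(6\int_{\tau_0}^1e\,d\tau\Big).$$
Finally, $Z$ is orthogonal to $dF$ at $\tau_0$, so Lemma \ref{dual} gives
$$S=\int_M\eta(Z)\,d\nu_{\tau_0}=\int_M\eta(Z)\,d\nu_1\leq\|\eta\|_{L^2(\nu_1)}\,a(1)^{1/2}.$$
Squaring and inserting the bound for $a(1)$ proves (\ref{decayeq}).
\end{proof}

\section{Pointwise estimate for the exterior derivative}

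At the curvature scale, Proposition \ref{decay} can be converted into a pointwise bound by the maximum principle.

\begin{theorem}\label{curl}
Let $\eta$ solve (\ref{heat}) along a Ricci flow on a closed manifold $M^m$ for $t\in[-1,0]$. Suppose that $0<r_0\leq1$ and that $|\Rm|\leq r_0^{-2}$ on $B_{g_0}(x,r_0)\times[-r_0^2,0]$. Then
\begin{equation}\label{curleq}
|d\eta|(x,0)\leq C(m)\exp\Big(3\int_{r_0^2}^1e_x\,d\tau\Big)\|\eta\|_{L^2(\nu_1)}.
\end{equation}
The exponential factor is at most $\exp\big(3\sqrt{|\cW(1)|\log(1/r_0)}\big)$.
\end{theorem}

\begin{proof}
In this proof all constants depend only on $m$. Take $F$ from Proposition \ref{decay} with $\tau_0=r_0^2$, and extend it to $[-r_0^2,0]$ by the heat equation. Then $\theta=\eta-dF$ solves (\ref{heat}), and $\alpha=d\theta=d\eta$ solves the Hodge heat equation on $2$-forms. Since $|\alpha|^2\leq4|\nabla\theta|^2$, (\ref{norms}) and the Weitzenb\"ock formula give
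\begin{equation}\label{boch}
\Box|\theta|^2\leq-\tfrac12|\alpha|^2,\qquad\Box|\alpha|^2\leq-2|\nabla\alpha|^2+C|\Rm||\alpha|^2.
\end{equation}

The metrics $g_t$, $t\in[-r_0^2,0]$, are uniformly equivalent on $B_{g_0}(x,r_0)$. This ball therefore contains $B_{g_t}(x,cr_0)$ for some $c>0$. By \cite[Lemma 8.3]{P}, $\Box\, d_t(x,\cdot)\geq-C/r_0$ in the barrier sense outside $B_{g_t}(x,cr_0/4)$. Choose a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$, and put
$$\psi=\Big(1+\frac t{r_0^2}\Big)\,\chi\Big(\frac{d_t(x,\cdot)}{cr_0}\Big).$$
Then $0\leq\psi\leq1$, $\psi(x,0)=1$, $\psi(\cdot,-r_0^2)=0$, and $|\Rm|\leq r_0^{-2}$ on the support of $\psi$. In the barrier sense,
$$|\nabla\psi|^2\leq Cr_0^{-2},\qquad\Box\psi^2\leq Cr_0^{-2}.$$
Combining (\ref{boch}) with
$$2\big|\langle\nabla\psi^2,\nabla|\alpha|^2\rangle\big|\leq2\psi^2|\nabla\alpha|^2+8|\nabla\psi|^2|\alpha|^2,$$
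we obtain $\Box(r_0^2\psi^2|\alpha|^2)\leq C_1|\alpha|^2$.

Let $v$ solve $\Box v=0$ with $v=|\theta|^2$ at $t=-r_0^2$, and set
$$Q=r_0^2\psi^2|\alpha|^2+2C_1(|\theta|^2-v).$$
Then $Q=0$ at $t=-r_0^2$, and $\Box Q\leq0$ in the barrier sense. The maximum principle gives $Q\leq0$. Evaluating at $(x,0)$,
$$r_0^2|d\eta|^2(x,0)\leq2C_1v(x,0)=2C_1\int_M|\eta-dF|^2d\nu_{r_0^2}.$$
Now (\ref{curleq}) follows from (\ref{decayeq}), and the last assertion is (\ref{CS}).
\end{proof}

\section{Ricci curvature estimates}

\begin{proposition}\label{ricci}
There exists $C=C(n,A)$ such that every $A$-admissible flow satisfies, for $t\in[-1,0]$,
\begin{eqnarray}
|\Ric|(x,t)&\leq&C\exp\Big(3\sqrt{A\log(1/r(x,t))}\Big),\label{r1}\\
\int_X\exp\Big(\frac1{6A}\log^2(2+|\Ric|)\Big)dV_{g_t}&\leq&C,\label{r2}
\end{eqnarray}
and $\|\Ric\|_{L^p(X,g_t)}\leq C^p$ for all $1\leq p<\infty$.
\end{proposition}

\begin{proof}
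We apply Theorem \ref{curl} on the time interval $[t-1,t]$, with base point $(x,t)$, to the form $\eta$ of Lemma \ref{eta}. By Lemma \ref{known} we may take $r_0=\epsilon\,r(x,t)$. The entropy of the conjugate heat kernel based at $(x,t)$ satisfies
$$0\geq\cW(1)\geq\mu[g_{t-1},1]\geq\mu[g_{-2},t+2]\geq-A.$$
Since $|\eta|\leq3\sqrt A$, we obtain
$$|d\eta|(x,t)\leq C\exp\Big(3\sqrt{A\log(1/\epsilon)}+3\sqrt{A\log(1/r(x,t))}\Big).$$
Together with $(1-2t)\Ric(\omega_t)=\omega_t-d\eta$, this proves (\ref{r1}).

From (\ref{r1}) we get $\log^2(2+|\Ric|)\leq C+18A\log(1/r)$. The integrand in (\ref{r2}) is therefore at most $Cr^{-3}$, and (\ref{r2}) follows from item 2 of Lemma \ref{known}.

Finally, $p\log y\leq\frac1{6A}\log^2y+\frac32Ap^2$ for $y>0$. So (\ref{r2}) gives $\int_X|\Ric|^pdV_{g_t}\leq Ce^{3Ap^2/2}$, which is the last assertion.
\end{proof}

Large exponents in Proposition \ref{ricci} give a gradient estimate for the scalar curvature.

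\begin{proposition}\label{scalar}
Every $A$-admissible flow satisfies $|\nabla R|\leq C(n,A)$ at time $0$.
\end{proposition}

\begin{proof}
Fix $x\in X$. For a smooth function $\phi$, let $w$ solve $\Box w=0$ with $w=\phi$ at time $-\tau$, and write $P_\tau\phi=w(\cdot,0)$. We have $\Box w^2=-2|\nabla w|^2$ and $\Box|\nabla w|^2\leq0$. By (\ref{diff}),
\begin{equation}\label{revP}
\int_X\phi^2d\nu_\tau\geq2\int_0^\tau\!\!\int_X|\nabla w|^2d\nu_\sigma\,d\sigma\geq2\tau|\nabla P_\tau\phi|^2(x).
\end{equation}
Since $\Box R=2|\Ric|^2$, Duhamel's formula gives
$$R(\cdot,0)=P_1\big(R(\cdot,-1)\big)+2\int_0^1P_\tau\big(|\Ric|^2(\cdot,-\tau)\big)\,d\tau.$$
By H\"older's inequality, item 3 of Lemma \ref{known} and Proposition \ref{ricci} with $p=8n$,
$$\Big(\int_X|\Ric|^4d\nu_\tau\Big)^{1/2}\leq\Big(C\tau^{-n}\int_X|\Ric|^{8n}dV_{g_{-\tau}}\Big)^{1/(4n)}\leq C\tau^{-1/4}.$$
Applying (\ref{revP}) to each term in Duhamel's formula, we conclude that
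$$|\nabla R|(x,0)\leq A+C\int_0^1\tau^{-3/4}d\tau\leq C.\qedhere$$
\end{proof}

\noindent{\it Proof of Theorems \ref{main} and \ref{flow}.} By Lemma \ref{adm}, Propositions \ref{ricci} and \ref{scalar} apply to every element of $\KR(n)$ with $A=A(n)$. They also apply to $g(s)$ for all $s\geq\log5$, with $A$ independent of $s$. For $0\leq s\leq\log5$ the estimates follow from the smoothness of the flow. \qed

\medskip
If in the proof of (\ref{r1}) we use (\ref{curleq}) directly, without (\ref{CS}), we obtain the estimate (\ref{dini}) stated in the introduction.

\section{Curvature of the limiting solitons}

We recall what is proved in \cite{PSS,GPSS}. The limit $(X_\infty,d_\infty)$ is the metric completion of $(X^{reg}_\infty,g_\infty)$, and its singular set is closed and has Hausdorff dimension at most $2n-4$. There are compact domains $K_i$ exhausting $X_\infty^{reg}$ and embeddings $\Phi_i:K_i\to X_i$, compatible with the Gromov-Hausdorff convergence, such that $\Phi_i^*g_i\to g_\infty$ smoothly on compact sets. By letting the $K_i$ grow slowly enough, we may assume that
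\begin{equation}\label{slow}
\sup_{K_i}\Big(|\Phi_i^*g_i-g_\infty|_{g_\infty}+|\Phi_i^*\Ric(g_i)-\Ric(g_\infty)|_{g_\infty}\Big)\longrightarrow0.
\end{equation}

\noindent{\it Proof of Theorem \ref{comp}.}
1. Let $x\in X_\infty^{reg}$ and $s<s'<r(x)$. The ball $B(x,s')$ is relatively compact in $X^{reg}_\infty$ and $|\Rm|\leq(s')^{-2}$ on it. By smooth convergence, the curvature radius of $g_i$ at $\Phi_i(x)$ is at least $s$ for large $i$. Hence (\ref{pt}) passes to the limit. Estimate (\ref{grad}) does so directly, and (\ref{int}) does so by Fatou's lemma.

2. By (\ref{grad}) the functions $R(g_i)$ are $C(n)$-Lipschitz, and $R(g_i)\circ\Phi_i\to R(g_\infty)$ on $X_\infty^{reg}$. So $R(g_\infty)$ is $C(n)$-Lipschitz for $d_\infty$ on the dense set $X^{reg}_\infty$, and it extends to $X_\infty$. Suppose that $x_i\in X_i$ converge to $x\in X_\infty$. For any $y\in X_\infty^{reg}$, comparing $x_i$ with $\Phi_i(y)$ gives
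$$\limsup_{i\to\infty}|R(g_i)(x_i)-R(g_\infty)(x)|\leq2C(n)\,d_\infty(x,y).$$
Letting $y\to x$ shows that $R(g_i)(x_i)\to R(g_\infty)(x)$. Since $X_\infty$ is compact, the convergence is uniform.

3. The conformal metrics $e^{-u_i/(n-1)}g_i$ are noncollapsed and have uniformly bounded Ricci curvature (\cite{Z}, \cite[Section 3]{PSS}), so the volume convergence theorem \cite{CC} applies to them. The $u_i$ are uniformly bounded and uniformly Lipschitz by (\ref{perel}), and the singular set has measure zero. It follows that $\Vol(X_i,g_i)\to\Vol(X_\infty^{reg},g_\infty)$.

By (\ref{slow}), the first integral in item 3 tends to zero, and so does $\Vol(X_i\setminus\Phi_i(K_i),g_i)$. Theorem \ref{main} with exponent $2p$ now gives
$$\int_{X_i\setminus\Phi_i(K_i)}|\Ric(g_i)|^pdV_{g_i}\leq\|\Ric(g_i)\|^p_{L^{2p}}\,\Vol\big(X_i\setminus\Phi_i(K_i),g_i\big)^{1/2}\longrightarrow0.$$
This completes the proof. \qed

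\end{document}
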